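# Néron models of period images and of moduli of polarized manifolds

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $\mathcal X$ be an integral model, over a number ring, of either a variety with a quasi-finite period map or a moduli stack of canonically polarized manifolds. We prove the following for almost all primes $p$: if $Y$ is smooth over $W=W(\overline{\mathbb F}_p)$, then a morphism $Y[\frac1p]\to\mathcal X$ extends to $Y$ as soon as it takes $W$-valued points to $W$-valued points. The variation of Hodge structure need not come from geometry, and the moduli problem need not satisfy a Torelli theorem. Thus pointwise good reduction implies good reduction for families of canonically polarized manifolds of any dimension, at large unramified primes. It also follows that all smooth projective varieties of these two kinds have projective Néron models outside finitely many primes. The proof rests on a maximum principle for semistable Higgs bundles on perfectoid curves.

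**Key words**: Néron models, integral models, good reduction, period maps, Higgs bundles, and perfectoid spaces.

**MSC 2020**: 11G18, 14D07, 14D22, 14F30, 14G20, and 14G45.

## §1. Introduction

Let $p$ be a prime. Let $k:=\overline{\mathbb F}_p$ and let $W$ be its ring of Witt vectors. Let $K\subseteq\mathbb C$ be a number field, with ring of integers $O_K$. By a *stack* we mean a separated Deligne–Mumford stack of finite type over the base. A line bundle on a complex stack is *ample* if a positive power of it comes from an ample line bundle on the coarse space.

**1.1. Definition.** A stack $\mathcal X$ over $W$ has the *pointwise extension property* if the following holds for every smooth $W$-scheme $Y$ and every $W$-morphism $f:Y[\frac1p]\to\mathcal X$. If $f(y)$ extends to a $W$-valued point of $\mathcal X$ for each $y\in Y(W)$, then $f$ extends to $Y$.

For a smooth, proper $W$-scheme the condition on the points $f(y)$ is automatic. In this case Definition 1.1 says that $\mathcal X$ is the Néron model of its generic fibre in the sense of [5].

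Vasiu [28] proved Morita's good reduction conjecture for abelian varieties with compact factors. He deduced that the smooth integral models of the corresponding Shimura varieties are projective Néron models. Morita's conjecture has since been proved in full ([18], [19]). We take up the other question suggested by [28] and by Milne's work [21]: which varieties, apart from those related to group schemes, have the Néron property? We show that it holds for the two main classes of varieties whose hyperbolicity comes from Hodge theory.

**1.2. Basic Theorem.** *Let $\mathcal X$ be a stack over $O_K[\frac1{N_0}]$ and let $X:=(\mathcal X_{\mathbb C})_{\rm red}$. Suppose that one of the following three conditions holds:*

**(a)** *$X$ is a projective scheme and carries a polarized complex variation of Hodge structure whose period map, defined on the universal cover, has discrete fibres;*

**(b)** *$X$ is a scheme and carries a polarized integral variation of Hodge structure whose period map has finite fibres;*

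**(c)** *there is a smooth projective morphism $\pi:V\to X$ with connected fibres such that $\omega_{V/X}$ is $\pi$-semiample and, for some $\nu\ge1$, the vector bundle $\pi_*\omega_{V/X}^{\nu}$ has positive rank and ample determinant.*

*Then there is a multiple $N$ of $N_0$ such that, for each prime $p\nmid N$ and each homomorphism $O_K\to W$, the stack $\mathcal X_W$ has the pointwise extension property.*

The singularities of $X$ are arbitrary. Condition (c) holds for the whole moduli stack of canonically polarized manifolds with given Hilbert polynomial. For smooth projective schemes we also obtain a criterion at a single prime, with an explicit bound.

**1.3. Theorem.** *Let $\mathcal X$ be a connected, smooth, projective $W$-scheme. Let $E=\bigoplus_iE^i$ be a system of Hodge bundles of rank $n<p$ on $\mathcal X$ whose reduction modulo $p$ is slope semistable and has vanishing Chern classes. If $\bigotimes_i\det(E^i)^{b_i}$ is ample for some integers $b_i$, then $\mathcal X$ is the Néron model of its generic fibre.*

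Extension theorems of this kind are known for moduli of curves [23], for moduli of abelian varieties ([11], [29]), and for Shimura varieties ([28], [13], [4], [20]). The closest earlier result is due to Bakker, Shankar, and Tsimerman [4]. It treats, at almost all primes, period images of variations that come from geometry, and it uses the crystalline local systems that the geometry provides. Cases (a) and (b) require no geometric origin and no Galois representation.

Cadoret and Tamagawa asked when pointwise good reduction of a family implies good reduction. Positive answers are known for curves, abelian varieties, K3 surfaces, and cubic fourfolds (see Gatine [12], Subsection 1.1). These rest on monodromy criteria or on period maps to Shimura varieties. Case (c) uses neither.

The special fibres can contain rational curves for all large $p$, as Moret-Bailly's pencils [22] show. So the theorems do not follow from the classical extension criterion for targets without rational curves.

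We outline the method. One reduces to the case when $Y$ is a curve over $W$ and $f$ is defined away from one closed point. Let $A$ be an ample line bundle on $\mathcal X$ and let $e$ be a generator of $f^*A$. If $f$ does not extend, then $e$ has norm at least $p$ along any section through that point, whereas it has norm $1$ at the Gauss point. We map $A$ into a semistable logarithmic Higgs bundle of some rank $n$. We then turn $e$ into a section of the associated generalized representation on a perfectoid cover of $Y$. Such sections obey the maximum principle up to the factor $p^{(n-1)/(p-1)}$, which is less than $p$ when $p>n$.

Several ingredients are due to others.

- The generalized representations are those of the $p$-adic Simpson correspondence ([10], [1]).
- Higgs–de Rham flows, and their use in producing representations, are due to Lan, Sheng, and Zuo [15]. They build on [9] and [24], and [8] is a precursor with zero Higgs field. We use the flows in the form established by Langer [17].
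- The Higgs bundles needed in case (c) come from the construction of Viehweg and Zuo [31]. Adapting that construction to a prescribed point is also a feature of [7].

Section 2 contains the preliminaries and the complex geometry. Section 3 proves the maximum principle and deduces an integrality theorem. Section 4 proves Theorems 1.2 and 1.3 and gives the applications.

## §2. Preliminaries

Subsections 2.1 to 2.3 concern Higgs bundles. In Subsections 2.4 and 2.5 we extract one common structure from conditions 1.2 (a) to (c). Lemma 2.6 reduces the extension problem to maps into projective space.

**2.1. Notations and conventions.** A *log pair* $(P,D)$ over $\mathbb C$, $k$, or $W$ consists of a connected, smooth, projective scheme $P$ and a relative simple normal crossings divisor $D$. A *system of Hodge bundles* on it is a graded vector bundle $E=\bigoplus E^i$ with linear maps
$$\theta:E^i\to E^{i-1}\otimes\Omega^1_P(\log D),\qquad \theta\wedge\theta=0.$$
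For a logarithmic vector field $\partial$, let $\theta(\partial)$ be the resulting endomorphism of $E$. These endomorphisms commute. If $E$ has rank $n$, any product of $n$ of them is zero.

Over $\mathbb C$ or $k$, we call $E$ *good* if $(E,\theta)$ is slope semistable and the Chern classes of $E$ vanish in $\mathbb Q_\ell$-cohomology, for all primes $\ell$ different from the characteristic. Over $W$, we call $E$ good if its reduction modulo $p$ is good.

We will use the following standard facts ([25], [6], [27]). Consider a polarized variation of Hodge structure on $P\setminus D$ over $\mathbb C$, with unipotent local monodromies. Its Hodge filtration extends by subbundles to Deligne's canonical extension, and the associated graded bundle $E$ is a good system of Hodge bundles. A local holomorphic section of $E$, defined off $D$ and of bounded Hodge norm, extends across $D$. When $D\ne\emptyset$ we need these facts only for integral variations.

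**2.2. The inverse Cartier transform.** Let $(P,D)$ be a log pair over $W$. A *chart* $\alpha$ is an affine open $Q\subseteq P$ with étale coordinates $x_1,\dots,x_d$ such that $D\cap Q$ is the zero locus of $x_1\cdots x_d$. Some of the $x_j$ may be units. Let $\partial_j$ be the basis dual to the $d\log x_j$, and let $\theta_j:=\theta(\partial_j)$. Let $F_\alpha$ be the Frobenius lift of the $p$-adic completion of $Q$ that takes $x_j$ to $x_j^p$. Let $F$ be the absolute Frobenius of $P_k$.

Let $E$ be a system of Hodge bundles of rank $n<p$ on $(P,D)_k$. Its inverse Cartier transform $H=C^{-1}(E)$ is the following bundle with integrable logarithmic connection ([24]; [14], Appendix). On the chart $\alpha$ it is
$$H_\alpha:=F^*E,\qquad \nabla(\partial_j)(F^*e)=-F^*(\theta_je).\tag{1}$$
If $\beta$ is a second chart, write $F_\beta(x_j)=x_j^p(1+ph_j)$. The gluing map $H_\beta\to H_\alpha$ is
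$$\exp\Big(-\sum_jh_jF^*\theta_j\Big).\tag{2}$$
Some sources use the opposite sign. This is immaterial, because the grading gives an isomorphism $(E,\theta)\simeq(E,-\theta)$.

**2.3. Fact** (Lan–Sheng–Zuo, Langer). *Let $E_0$ be a good system of Hodge bundles of rank $n<p$ on $(P,D)_k$. There is an eventually periodic sequence $E_0,E_1,\dots$ of such systems with the following property. Each $H_i:=C^{-1}(E_i)$ has a Griffiths transverse filtration by subbundles*
$$H_i={\rm Fil}^0\supseteq\dots\supseteq{\rm Fil}^{n}=0$$
*whose associated graded Higgs bundle is isomorphic to $E_{i+1}$.*

*Proof:* By [17], Subsection 1.1, there is a canonical sequence of slope semistable systems of Hodge sheaves, each of which is the graded sheaf of a Griffiths transverse filtration on the inverse Cartier transform of the previous one.

The sheaves $C^{-1}(E_i)$ and $F^*E_i$ have the same class in $K$-theory. So all Chern classes of all the $E_i$ vanish. On a liftable pair, a slope semistable logarithmic Higgs sheaf of rank at most $p$ with vanishing Chern classes is locally free ([17], Theorem 2.2; on curves this is clear). Thus the filtrations are by subbundles. After deleting repeated steps we have ${\rm Fil}^n=0$.

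The $E_i$ form a bounded family ([17], Subsection 1.1). As the sequence is canonical, they are all defined over one finite field. Hence two of them are isomorphic, and we repeat the part of the sequence between these two. $\square$

**2.4. Viehweg–Zuo data.** Let $X$ be a smooth, connected stack over $\mathbb C$ or $W$, and let $A$ be a vector bundle on $X$. A *datum* for $(X,A)$ consists of:

**(i)** a log pair $(P,D)$, an open subscheme $X'\subseteq P$, a proper surjective morphism $\mu:X'\to X$, and an open substack $X^\circ\subseteq X$ such that $\mu^{-1}(X^\circ)\cap D=\emptyset$;

**(ii)** a good system of Hodge bundles $E$ on $(P,D)$, an integer $t$, and linear maps
$$a_j:\mu^*(A\otimes{\rm Sym}^jT_X)\to E^{t-j}|_{X'}\qquad(j\ge0).$$

We require that $a_0$ be injective on the fibres at all points of $\mu^{-1}(X^\circ)$. We also require that, for all logarithmic vector fields $\partial$ on $X'$,
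$$\theta(\partial)\,a_j(e\otimes\tau)=a_{j+1}\big(e\otimes d\mu(\partial)\tau\big).\tag{3}$$
We call $X^\circ$ the *domain* of the datum, and the rank of $E$ its *rank*. The essential point is that $a_j$ is defined on all vector fields of $X$, although $\theta$ has poles along $D$.

**2.5. Proposition.** *Let $X$ be as in Theorem 1.2. There is an ample line bundle $A$ on $X$ with the following property. If $g:X_1\to X$ is a projective morphism from a smooth, connected stack, then each point of $X_1$ lies in the domain of a datum for $(X_1,g^*A)$.*

*Proof:* We first treat cases (a) and (b). Let $\mathbb V$ be the variation and let $r_i$ be the rank of ${\rm Fil}^i$. The Griffiths bundle $\bigotimes_i\det{\rm Fil}^i$ is the smallest non-zero step of the Hodge filtration of $\bigotimes_i\bigwedge^{r_i}\mathbb V$.

In case (a) this line bundle is algebraic by GAGA. On a resolution of any irreducible subvariety, its curvature is semipositive, and it is positive where the period map is immersive. So it is ample by the Nakai–Moishezon criterion. In case (b) a power of it is algebraic and ample, and on smooth varieties over $X$ its algebraic structure is that of the canonical extension ([3], Theorem 1.1 and Section 6).

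In both cases we obtain an ample $A$ which is the smallest Hodge step of a variation $\mathbb V'$. In case (a) take $P=X'=X_1$. In case (b) let $X'\to X_1$ be a connected finite étale cover that trivializes $\mathbb V/3\mathbb V$, and choose a log pair with $P\setminus D=X'$. The local monodromies are then unipotent. Let $E$ be the system of Hodge bundles of $\mathbb V'$, let $X^\circ:=X_1$, and let $a_j$ be the $j$-th iterate of the Higgs field on $A$. This is a datum.

We now treat case (c), with $A:=\det\pi_*\omega_{V/X}^\nu$.

*Positivity.* Choose a finite surjective morphism $T\to X$ from a reduced scheme ([16], Theorem 16.6). As $A$ is ample, $T$ is quasi-projective. Choose $q\ge2$ such that $\omega_{V/X}^q$ is generated relative to $X$. By [30], Theorem 6.22, the pluricanonical direct images are locally free and commute with base change, and for some $\iota\ge1$ the bundle
$${\rm Sym}^\iota(\pi_*\omega_{V/X}^q)\otimes A^{-1}$$
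is weakly positive over all of $T$. Thus for some $b\ge1$ its $2b$-th symmetric power, tensored with $A^b$, is globally generated on $T$. So $\omega_{V/X}^r\otimes\pi^*A^{-1}$ is semiample on $V_T$, where $r:=2\iota q$.

Replace $X$ by $X_1$, and replace $V$ by the $r$-fold fibre power of its pull back. Then
$$L:=\omega_{V/X}\otimes\pi^*A^{-1}$$
becomes semiample on a finite cover of $V$. As $V$ is normal, taking norms of sections shows that $L$ is semiample.

*The cyclic cover.* Fix $x\in X(\mathbb C)$. Choose $m$ such that $L^m$ is globally generated. By Bertini's theorem, a general section $s$ of $L^m$ has a smooth zero divisor, both on $V$ and on the fibre $V_x$. Let $V'\to V$ be the cover obtained by extracting an $m$-th root of $s$, and let $\pi':V'\to X$ be the projection. The stack $V'$ is smooth. Let $X^\circ$ be the open substack over which $\pi'$ is smooth and $s$ vanishes identically on no fibre. It contains $x$.

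Let $c$ be the relative dimension of $\pi$. Multiplication by $s^{1/m}$ and pull back of forms give maps
$$R^j\pi_*(\Omega^{c-j}_{V/X}\otimes L^{-1})\big|_{X^\circ}\longrightarrow R^j\pi'_*\Omega^{c-j}_{V'/X}\big|_{X^\circ}.\tag{4}$$
On both sides the Kodaira–Spencer operators are the connecting maps for the filtration of differential forms by powers of $\Omega^1_X$. Pull back respects this filtration, so the maps (4) commute with these operators. On the left side the operators are defined over all of $X$. On the right side they form the Higgs field $\theta$ of $R^c\pi'_*\mathbb Z$.

For $j=0$ the source of (4) is $A|_{X^\circ}$, and (4) is a fibrewise injective map $a_0$. Over $X^\circ$ put
$$a_j(e\otimes\partial_1\cdots\partial_j):=\theta(\partial_1)\cdots\theta(\partial_j)a_0(e).$$

*Boundedness.* Let $e,\partial_1,\dots,\partial_j$ be holomorphic sections on a small ball $\Delta$ in an étale chart of $X$. We do not assume that $\Delta$ lies over $X^\circ$. The section just defined is the image under (4) of a class in $H^j(V_\Delta,\Omega^{c-j}_{V/X}\otimes L^{-1})$.

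Lift a Dolbeault representative of this class to a smooth $L^{-1}$-valued form on $V_\Delta$, pull it back, and multiply it by $s^{1/m}$. The result is a smooth form $\gamma$ on the manifold $V'_\Delta$. Its restrictions to the fibres over $X^\circ$ represent $a_j(e\otimes\partial_1\cdots\partial_j)$.

Shrink $\Delta$ and choose a Kähler form on $V'_\Delta$ in the class of a relatively ample line bundle. Then $\gamma$ is bounded and the smooth fibres have constant volume. So the fibrewise $L^2$-norms of $\gamma$ are bounded. Harmonic representatives minimize the $L^2$-norm. Hence the Hodge norm of $a_j(e\otimes\partial_1\cdots\partial_j)$ is bounded.

*The datum.* Take a proper, generically finite cover of $X$ by a quasi-projective variety. Normalize it in a cover that trivializes the reduction modulo $3$ of $R^c\pi'_*\mathbb Z/{\rm torsion}$. Then compactify and resolve. We get a log pair $(P,D)$, an open $X'\subseteq P$, and a proper surjection $\mu:X'\to X$ with $P\setminus D=\mu^{-1}(X^\circ)$. The pulled back variation has unipotent local monodromies. Let $E$ be its system of Hodge bundles. By boundedness and Subsection 2.1, the maps $\mu^*a_j$ have no poles along $D\cap X'$. Identity (3) holds off $D$, and hence on $X'$. $\square$

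**2.6. Lemma.** *Let $\mathcal X$ be a stack over $W$ whose automorphism groups have order prime to $p$. Let $\rho$ be a proper, quasi-finite morphism from $\mathcal X$ to an open subscheme of $\mathbb P^M_W$. Let $Y$ be smooth over $W$, let $f:Y[\frac1p]\to\mathcal X$ be a morphism, and let $y\in Y(W)$ have closed point $y_0$. Suppose that $f(y)$ extends to a $W$-valued point, and that $\rho f$ extends near $y_0$ to a morphism into $\mathbb P^M_W$. Then $f$ extends near $y_0$.*

*Proof:* The extension of $\rho f$ takes $y_0$ into the given open subscheme, since $f(y)$ extends. Let $Y^h$ be the henselization of $Y$ at $y_0$. The stack $\mathcal X\times_{\mathbb P^M}Y^h$ is a finite disjoint union of quotients $[T/G]$, with $T$ finite over $Y^h$ and $G$ of order prime to $p$ (cf. [2], Lemma 2.2.3). So $f$ is given by a $G$-torsor on $Y^h[\frac1p]$ together with an equivariant map to $T$.

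By Abhyankar's lemma this torsor is split by a root of $p$. Hence it is trivial if its restriction along $y$ is trivial. That restriction extends to ${\rm Spec}(W)$, so it is trivial. Thus $f$ lifts to a section $Y^h[\frac1p]\to T$, which extends to $Y^h$ by normality.

As $\mathcal X$ is separated and $Y$ is normal, extensions are unique up to unique isomorphism. So they descend from étale neighbourhoods, and they glue. $\square$

## §3. A maximum principle

In this section $\mathcal X$ is a smooth, connected stack over $W$ and $A$ is a vector bundle on it. We fix a datum for $(\mathcal X,A)$ of rank $n<p$, with domain $\mathcal X^\circ$. We put $w:=n-1$, so that $w<p-1$.

Let $Y={\rm Spec}(B)$ be an integral, smooth, affine curve over $W$ with integral special fibre. Let $U\subseteq Y$ be the complement of finitely many closed points of the special fibre.

**3.1. Theorem.** *Let $f:U\to\mathcal X$ be a $W$-morphism. Let $y\in Y(W)$ be such that $f(y)$ extends to a $W$-valued point $x$ of $\mathcal X^\circ$. Then for each $e\in H^0(U,f^*A)$, the value $e(y)\in(x^*A)[\frac1p]$ belongs to the lattice $x^*A$.*

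**3.1.1. On the proof.** Subsection 3.2 attaches to $E$ a lattice $\mathcal V(E)$ on a perfectoid cover of $Y$. Lemma 3.3 shows that one step of the flow of Fact 2.3 changes this lattice modulo $p$ by a Frobenius pull back and a bounded modification. Subsection 3.4 derives the maximum principle from this. Subsection 3.5 applies it to a section built from $e$.

**3.2. Notations.** We normalize absolute values by $|p|=p^{-1}$. Choose compatible roots $\varpi_i:=p^{1/p^i}$ in $\mathbb C_p$. They define $u\in\mathbb C_p^\flat$ with $|u|=p^{-1}$.

Let $\widehat B$ be the $p$-adic completion of $B$; it is a normal domain. Let $\overline B$ be its integral closure in an algebraic closure of its field of fractions. Frobenius induces a bijection $\overline B/\varpi_1\to\overline B/p$. So the ring $R$, obtained by completing $\overline B$ and inverting $p$, is a perfectoid $\mathbb C_p$-algebra. Let $Z:={\rm Spa}(R,R^\circ)$.

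By a *point* of $Z$ we mean a point of rank one. Let $\partial Z$ be the set of points that induce the $p$-adic norm on $\widehat B$.

On $Z$ we have the sheaves $\mathcal O^+$, $S:=\mathcal O^{\flat+}$, and $\mathbb A_{\inf}:=W(S)$, with $S/u=\mathcal O^+/p$. On rational subsets, the kernel of the surjection $\mathbb A_{\inf}\to\mathcal O^+$ is generated by the non-zero divisor $\xi:=[u]-p$. We write $\varphi$ for Frobenius. It induces an isomorphism $S/u\to S/u^p$.

We will use the following property.

**(\*)** *Let $\varpi\in\mathbb C_p$ satisfy $0<|\varpi|<1$. If a global section of $\mathcal O^+/\varpi$ vanishes at all points of $\partial Z$, then it vanishes at all points of $Z$.*

To see this, note first that $\sup_Z|g|=\sup_{\partial Z}|g|$ for all $g\in R$. For $g\in\overline B[\frac1p]$ this follows from the Newton polygon of the minimal polynomial of $g$, and the general case follows by density. Next, $H^1(Z,\mathcal O^+)$ is killed by every $\epsilon\in\mathbb C_p$ with $|\epsilon|<1$ ([26], Theorem 6.3). So $\epsilon$ times the given section lifts to $R^\circ$. The lift is bounded by $|\varpi|$ on $\partial Z$, hence on $Z$. Letting $|\epsilon|$ tend to $1$ gives (\*).

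**3.2.1. Frames.** The ring $\overline B[\frac1p]$ is a union of Dedekind rings, and its field of fractions is algebraically closed. As $\mu$ is proper and surjective, $f$ lifts to a morphism
$$f':{\rm Spec}(\overline B[\tfrac1p])\to X'.$$
Its generic point is not mapped into $D$, because $f(y)$ lies in $\mathcal X^\circ$. As $P$ is proper, we also get a morphism of locally ringed spaces $f':(Z,\mathcal O^+)\to P$.

A *frame* on a rational subset $Z'\subseteq Z$ consists of a chart $(Q,x_1,\dots,x_d)$ with $f'(Z')\subseteq Q$, together with compatible systems of $p$-power roots of the $f'^*x_j$ in the field of fractions of $\overline B$. By normality these roots are regular on the preimage of $Q$. So they define elements $x_j^\flat\in S(Z')$. Frames exist locally on $Z$.

The zero set of $f'^*x_j$ contains no non-empty rational subset. Indeed, such a subset is the preimage of a rational subset of an affinoid curve finite over $\widehat B[\frac1p]$, and on such a curve $f'^*x_j$ has finitely many zeros. Thus $f'^*x_j$, $x_j^\flat$, and $[x_j^\flat]$ are non-zero divisors.

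By étaleness, a frame determines a unique lift $\alpha:\mathcal O(Q)\to\mathbb A_{\inf}(Z')$ of $f'^*$ with $\alpha(x_j)=[x_j^\flat]$. It satisfies $\varphi\alpha=\alpha F_\alpha$. We use the same letter for the frame, its chart, and this lift.

Let $\beta$ be a second frame. Locally each $x_j$ is a unit, or a unit times a coordinate of $\beta$. Hence there are unique elements
$$r_j=1+\xi\eta_j\in\mathbb A_{\inf}\quad\text{such that}\quad\beta(x_j)=r_j\,\alpha(x_j).$$
Reducing the $\eta_j$ modulo $\xi$, we put $\eta_{\alpha\beta}:=\sum_j\eta_j\partial_j$. This is a section of $f'^*T_P(-\log D)$. As a derivation it equals $(\beta-\alpha)/\xi$ modulo $\xi$. Therefore $\eta_{\alpha\gamma}=\eta_{\alpha\beta}+\eta_{\beta\gamma}$.

**3.2.2. The sheaf $\mathcal V(E)$.** Let $\mathcal V(E)$ be the locally free $\mathcal O^+$-module whose sections are the collections $(v_\alpha)$ of sections of $f'^*E$, one for each frame, such that
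$$v_\alpha=\exp(\theta(\eta_{\alpha\beta}))\,v_\beta.\tag{5}$$
The exponential is integral because $n<p$. For a system of Hodge bundles of rank $n$ on $(P,D)_k$, the same formula defines a locally free $S/u$-module.

For an $S/u$-module $\mathcal V$, put $\varphi^*\mathcal V:=\mathcal V\otimes_{S/u,\varphi}S/u^p$. A submodule of a locally free $S/u^p$-module is *of height $\le w$* if, locally, it is generated by elements $u^{m_j}b_j$, where the $b_j$ form a basis and $0\le m_j\le w$.

**3.3. Lemma.** *Let $E_0:=E/pE$, let $E_i$ be as in Fact 2.3, and let $\mathcal V_i:=\mathcal V(E_i)$. Then $\varphi^*\mathcal V_i$ has a submodule $\mathcal F_i$ of height $\le w$ such that $\mathcal F_i/u\mathcal F_i\simeq\mathcal V_{i+1}$.*

*Proof:* Let $H:=C^{-1}(E_i)$. In this proof, pull backs via frames are taken over $S/u^p$. By (1) we have $\alpha^*H=\varphi^*f'^*E_i$.

For two frames $\alpha$ and $\beta$, put
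$$\ell_j:=\sum_{m=1}^{p-1}\frac{(-1)^{m-1}}{m}(r_j-1)^m.$$
Modulo $p$ we have $\ell_j\equiv u\eta_j\pmod{u^2}$. For a function $g$ on the chart, the following holds in $S/u^p$:
$$\beta(g)=\sum_{|I|<p}\frac{\ell^I}{I!}\,\alpha(\partial^Ig).$$
Indeed, both sides are ring homomorphisms, and they agree modulo $u$ and on the $x_j$. So we have the linear Taylor isomorphism
$$\epsilon:\beta^*H\to\alpha^*H,\qquad\epsilon(\beta^*b)=\sum_{|I|<p}\frac{\ell^I}{I!}\,\alpha^*(\nabla(\partial)^Ib).\tag{6}$$
By (1) and (2), it corresponds to the following automorphism of $\varphi^*f'^*E_i$:
$$\exp\Big(-\sum_j\big(\ell_j+\beta(h_j)\big)\varphi^*\theta_j\Big).\tag{7}$$

Apply $\varphi$ to the identity $\beta(x_j)=r_j\alpha(x_j)$ and cancel $\alpha(x_j)^p$. This gives
$$\varphi(r_j)=r_j^p\,(1+p\beta(h_j)).$$
Modulo the ideal $([u]^p,p^2)$ we have $\varphi(\xi)\equiv-p$ and $\xi^p\equiv0$. Therefore $\varphi(r_j)\equiv1-p\varphi(\eta_j)$ and $r_j^p\equiv1+p\ell_j$. As $\mathbb A_{\inf}/[u]^p$ has no $p$-torsion, we get
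$$\ell_j+\beta(h_j)=-\varphi(\eta_j)\quad\text{in }S/u^p.$$
So (7) is the pull back via $\varphi$ of the gluing map (5). In other words, the modules $\alpha^*H$, glued by the maps $\epsilon$, form $\varphi^*\mathcal V_i$.

Now put
$$\mathcal F_\alpha:=\sum_{m=0}^wu^{w-m}\alpha^*{\rm Fil}^m.$$
By (6) and Griffiths transversality, these submodules glue to a submodule $\mathcal F_i$ of height $\le w$. We identify $\mathcal F_\alpha/u\mathcal F_\alpha$ with $f'^*E_{i+1}$ by sending $u^{w-m}\alpha^*b$, for $b\in{\rm Fil}^m$, to the class of $b$ in ${\rm Gr}^m$.

Under this identification, the term of index $I$ in (6) becomes $\eta^I\theta^I/I!$, where $\theta$ is now the Higgs field of $E_{i+1}$. The terms with $|I|>m$ lie in $u^{w+1}\alpha^*H\subseteq u\mathcal F_\alpha$, so they contribute zero. Thus $\epsilon$ induces the gluing map (5) of $\mathcal V_{i+1}$. $\square$

**3.4. Proposition.** *Let $v$ be a global section of $\mathcal V(E)\otimes_{\mathcal O^+}\mathcal O$. Let $|v|$ be its pointwise norm with respect to the lattice $\mathcal V(E)$. Then*
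$$\sup_Z|v|\le p^{w/(p-1)}\sup_{\partial Z}|v|.$$

We first treat the periodic part of the flow, using equations of Fontaine–Laffaille type (cf. [9]).

**3.4.1. Lemma.** *Let $\mathcal V$ be a locally free $S/u$-module of finite rank $m$. Suppose we are given a submodule $\mathcal F\subseteq\varphi^*\mathcal V$ of height $\le w$ and an isomorphism $\mathcal F/u\mathcal F\simeq\mathcal V$. Let $s$ be a global section of $\mathcal V$ that vanishes on $\partial Z$. Then all local lifts of the coordinates of $s$ have absolute value at most $p^{-1+w/(p-1)}$.*

*Proof:* Choose a local basis of $\mathcal V$, and lift it to generators of $\mathcal F$. Express these generators in the induced basis of $\varphi^*\mathcal V$, and lift the resulting matrix to a matrix $\Phi$ over $S$. By the height condition, $\Psi:=u^w\Phi^{-1}$ has entries in $S$.

Let $z$ be a point. Let $\Omega$ be a completed algebraic closure of the tilt of its residue field, with valuation ring $O$. Let $L_z$ be the set of linear forms $\lambda:\mathcal V\otimes O/u\to O/u$ with the following two properties:

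- $\varphi^*\lambda$ maps $\mathcal F$ into $u^wO/u^p$;
- $u^{-w}\varphi^*\lambda$ induces $\lambda$ on $\mathcal F/u\mathcal F$.

This set does not depend on any choice. Write $\lambda^{(p)}$ for the entrywise $p$-th power. In coordinates, $L_z$ consists of the row vectors $\lambda$ modulo $u$ such that $u^{-w}\lambda^{(p)}\Phi\equiv\lambda\pmod u$.

As $w<p-1$, the map $\lambda\mapsto u^{-w}\lambda^{(p)}\Phi$ is a contraction on each of these residue classes. So each class contains exactly one solution of
$$\lambda^{(p)}=\lambda\Psi.\tag{8}$$
Every solution of (8) in $\Omega^m$ is integral, because $\Psi$ is integral. Thus $L_z$ is in bijection with the set of solutions of (8).

By Lang's theorem there is $\Lambda\in{\rm GL}_m(\Omega)$ whose rows solve (8). We have $(\Lambda^{-1})^{(p)}=u^{-w}\Phi\Lambda^{-1}$. So the entries of $\Lambda^{-1}$ have absolute value at most $p^{w/(p-1)}$. It therefore suffices to prove that $\lambda(s)=0$ in $O/u$ for all $z$ and all $\lambda\in L_z$.

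Suppose not, and let $M\in(p^{-1},1]$ be the supremum of the absolute values of the non-zero elements $\lambda(s)$. Lift the coordinates of $s$ locally to a column $\tilde s$ over $S$. Equation (8) defines a finite free $S$-algebra of rank $p^m$, which is étale after inverting $u$. Let
$$T^{p^m}+\chi_1T^{p^m-1}+\dots+\chi_{p^m}$$
be the characteristic polynomial of its element $\lambda\tilde s$. At each point $z$, the roots of this polynomial reduce modulo $u$ to the elements $\lambda(s)$, $\lambda\in L_z$, counted with multiplicity.

Fix $\varpi\in\mathbb C_p^\flat$ with $(pM)^{-1}<|\varpi|<1$. Let $c\in\mathbb C_p^\flat$ satisfy $|c|>M$. The functions $\chi_j/c^j$ are topologically nilpotent, so they lie in $S$. A change of the local choices alters them by functions bounded by $(p|c|)^{-1}<|\varpi|$. Hence they define global sections of $S/\varpi=\mathcal O^+/\varpi^\sharp$.

These sections vanish on $\partial Z$. By (\*) they vanish at all points. So every root has absolute value at most $|c|\,|\varpi|^{1/p^m}$, and therefore $M\le|c|\,|\varpi|^{1/p^m}$. Letting $|c|$ tend to $M$ gives a contradiction. $\square$

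**3.4.2. Proof of Proposition 3.4.** We construct locally free $\mathcal O^+$-modules $\mathcal V(E)=N_0\supseteq N_1\supseteq\cdots$ such that
$$\varpi_{i+1}^wN_i\subseteq N_{i+1}.$$
We also construct bijections $\psi_i:N_i/\varpi_iN_i\to\mathcal V_i$ that are semilinear for the $p^i$-th power isomorphism $\mathcal O^+/\varpi_i\to\mathcal O^+/p$.

Let $\psi_0$ be the identity. Given $\psi_i$, compose it with the bijection $\mathcal V_i\to\varphi^*\mathcal V_i$. The composite is semilinear for an isomorphism $\mathcal O^+/\varpi_i\to S/u^p$ that takes $\varpi_{i+1}$ to $u$. Let $N_{i+1}\subseteq N_i$ be the preimage of the module $\mathcal F_i$ of Lemma 3.3. Locally it has a basis $\varpi_{i+1}^{m_j}b_j$, where the $b_j$ form a basis of $N_i$ and $0\le m_j\le w$. As $w+1\le p$, we have $\varpi_iN_i\subseteq\varpi_{i+1}N_{i+1}$. So we obtain
$$\psi_{i+1}:N_{i+1}/\varpi_{i+1}N_{i+1}\simeq\mathcal F_i/u\mathcal F_i\simeq\mathcal V_{i+1}.$$

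Let $|v|_i$ be the norm of $v$ with respect to $N_i$. Since $\sum_{i\ge1}w/p^i=w/(p-1)$, we have
$$|v|\le|v|_i\le p^{w/(p-1)}|v|.\tag{9}$$
We can assume that $v\ne0$. Let $M_i:=\sup_Z|v|_i$, which is finite because $Z$ is quasi-compact.

Let $i$ lie in the periodic part of the flow. Then $\mathcal V_i$ is a direct summand of a module to which Lemma 3.4.1 applies, namely the sum of the $\mathcal V_j$ over one period. We claim that
$$M_i\le p^{1/p^i}\sup_{\partial Z}|v|_i.\tag{10}$$
Suppose not, and take $c\in\mathbb C_p$ with $|c|>M_i$. Then $v/c$ is a section of $N_i$, and $\psi_i(v/c)$ vanishes on $\partial Z$. Lemma 3.4.1 gives
$$(M_i/|c|)^{p^i}\le p^{-1+w/(p-1)}<1.$$
This is false when $|c|$ is close to $M_i$. So (10) holds. The proposition follows from (9) and (10) by letting $i\to\infty$. $\square$

**3.5. End of the proof of Theorem 3.1.** As $B$ is smooth over $W$, the map $B\to R^\circ$ lifts to a $W$-algebra homomorphism
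$$\iota:B\to\mathbb A_{\inf}(Z)/\xi^2.$$
Let $\alpha$ be a frame. Over $(\mathbb A_{\inf}/\xi^2)[\frac1p]$ we have two lifts of the $\mathcal O$-valued point $f$ of $\mathcal X$. One is $f\circ\iota$ and the other is $\mu\circ\alpha$. The first minus the second, divided by $\xi$, is a section $\eta_\alpha$ of $f^*T_{\mathcal X}\otimes\mathcal O$. By construction,
$$\eta_\alpha=\eta_\beta+d\mu(\eta_{\alpha\beta}).$$
Put
$$v_\alpha:=\sum_{j=0}^{w}\frac1{j!}\,a_j(e\otimes\eta_\alpha^j).$$
The maps $a_j$ vanish for $j>w$. Indeed, $d\mu$ is generically surjective, so this follows from (3) and the nilpotence of $\theta$. By (3) and the binomial formula, the $v_\alpha$ satisfy (5). So they define a global section $v$ of $\mathcal V(E)\otimes\mathcal O$.

Let $z\in\partial Z$, and let $O_z$ be the valuation ring of its completed residue field. The $O_z$-valued point of $Y$ defined by $z$ lies in $U$, and so does its lift $\iota$. As $\mu$ is proper, the $O_z$-valued point $f'(z)$ of $P$ lies in $X'$. Hence at $z$ both lifts are defined over $\mathbb A_{\inf}(O_z)/\xi^2$. They lift the same $O_z$-valued point, because $\mathcal X$ is separated. Thus $\eta_\alpha$ is integral at $z$. So is $e$, and therefore $|v|\le1$ at $z$.

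Now choose a point $z$ above $y$. Again by properness, the $O_z$-valued point $f'(z)$ lies in $X'$ and lifts $x$. So it lies in $\mu^{-1}(\mathcal X^\circ)$, where $a_0$ is a locally split injection. The component of $v_\alpha$ in $E^t$ is $a_0(e)$. Thus the norm of $e(y)$ with respect to $x^*A$ is at most the value of $|v|$ at $z$. Proposition 3.4 gives
$$|e(y)|\le p^{w/(p-1)}<p.$$
The non-zero norms on $(x^*A)[\frac1p]$ are integral powers of $p$. Hence $|e(y)|\le1$. $\square$

## §4. Proofs of Theorems 1.2 and 1.3, examples, and applications

**4.1. Proof of Theorem 1.2.** Smooth $W$-schemes are reduced and flat. So we can replace $\mathcal X$ by the reduced closure of its generic fibre, and then $\mathcal X_{\mathbb C}=X$. We make the following choices over $\mathbb C$.

**(i)** Let $A$ be as in Proposition 2.5. Choose sections $s_0,\dots,s_M$ of a power $A^m$ that define an immersion of the coarse space of $X$ into $\mathbb P^M$. They give a proper, quasi-finite morphism $\rho$ from $X$ to an open subscheme of $\mathbb P^M$.

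**(ii)** By resolution of singularities and noetherian induction, choose finitely many projective morphisms $X_i\to X$ from smooth, connected stacks, and a finite stratification of $X$, such that each stratum lifts to some $X_i$.

**(iii)** For each $i$, choose finitely many data for $(X_i,A|_{X_i})$ whose domains cover $X_i$. This is possible by Proposition 2.5.

All these objects descend to a finitely generated $O_K[\frac1{N_0}]$-subalgebra $R_0$ of $\mathbb C$. After localizing $R_0$, we can assume that it is smooth over $O_K$ and that all the properties listed above hold over $R_0$. For goodness we use the openness of slope semistability in projective families, and smooth proper base change for the Chern classes.

Choose a multiple $N$ of $N_0$ such that the image of ${\rm Spec}(R_0)$ contains ${\rm Spec}(O_K[\frac1N])$. We also require that each prime $p\nmid N$ be larger than the ranks of the data in (iii) and than the orders of the automorphism groups of $\mathcal X$. For $p\nmid N$, each homomorphism $O_K\to W$ extends to $R_0$ by Hensel's lemma. We pull everything back to $W$, and we write $\mathcal X$ and $\mathcal X_i$ for the resulting stacks.

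Let $Y$ and $f$ satisfy the hypothesis of Definition 1.1. Each closed point of the special fibre of $Y$ lies on a section. By Lemma 2.6, it suffices to show that the rational map $\rho f$ to $\mathbb P^M_W$ is regular at each such point $y_0$. It is regular on an open subscheme $U$ whose complement lies in the special fibre and has codimension at least $2$ in $Y$. By Lemma 2.6 again, $f$ extends to $U$.

Shrink $Y$ around $y_0$. As $Y$ is regular, we can assume that $f^*A$ has a generator $e$ on $U$. Write
$$f^*s_l=g_l\,e^m,\qquad g_l\in\mathcal O(U)=\mathcal O(Y).$$
We have to show that some $g_l$ is a unit at $y_0$. We can assume that $Y$ has positive relative dimension, as otherwise $U=Y$.

Choose a section $y$ through $y_0$, and let $x\in\mathcal X(W)$ extend $f(y)$. Choose étale coordinates on $Y$ that vanish along $y$. Near $y_0$, the preimage of a general line through the origin is a smooth curve $Y'$ over $W$. It contains $y$ and meets $Y\setminus U$ at most in $y_0$. We shrink $Y'$ so that it is as in Section 3.

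By (ii), $f$ lifts to some $\mathcal X_i$ at the generic point of $Y'$. By the valuative criterion for $\mathcal X_i\to\mathcal X$, this lift extends to the complement $U'$ of finitely many closed points of the special fibre of $Y'$. For the same reason, its value at $y$ extends to a $W$-valued point of $\mathcal X_i$ above $x$. That point lies in the domain of one of the data in (iii). Theorem 3.1 gives $e(y)\in x^*A$.

Some $s_l(x)$ generates $x^*A^m$. We have $s_l(x)=g_l(y)e(y)^m$ with $g_l(y)\in W$. So $g_l(y)$ is a unit, and hence $g_l$ is a unit at $y_0$. $\square$

**4.2. Proof of Theorem 1.3.** For each $i$ we have a datum of rank $n$ for $(\mathcal X,E^i)$. It is given by $P=X'=\mathcal X^\circ=\mathcal X$, by $D=\emptyset$, and by the iterates of $\theta$. The dual of $E$ is also good, so we have such a datum for $(\mathcal X,(E^i)^\vee)$ as well.

Let $A:=\bigotimes_i\det(E^i)^{b_i}$. We repeat the argument of Subsection 4.1 up to the choice of $Y'$, and we put $U':=U\cap Y'$. As $Y'$ is regular of dimension $2$, we can shrink it so that each $f^*E^i$ is free on $U'$.

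By Theorem 3.1, both a basis of $f^*E^i$ and its dual basis have integral values at $y$. So the values of the basis form a basis of $x^*E^i$. The generator $e$ of $f^*A$ differs from the generator defined by these bases by a unit on $Y'$. Hence $e(y)$ generates $x^*A$, and we conclude as in Subsection 4.1. $\square$

**4.3. Canonically polarized manifolds.** Fix a polynomial $h$ and an integer $\nu\ge2$. Let $\mathcal M$ be the moduli stack of smooth, projective, geometrically connected varieties whose canonical bundle $\omega$ has Hilbert polynomial $h$, and for which $\omega^\nu$ is very ample with no higher cohomology. By Matsusaka's theorem, for large $\nu$ the stack $\mathcal M_{\mathbb Q}$ parametrizes all canonically polarized manifolds with Hilbert polynomial $h$.

The stack $\mathcal M$ is of finite type over $\mathbb Z$. It is separated and Deligne–Mumford over $\mathbb Q$, and hence over some $\mathbb Z[\frac1{N_0}]$. By [30], Theorem 1.11, the determinant of a suitable pluricanonical direct image is ample on $\mathcal M_{\mathbb C}$. So condition 1.2 (c) holds, and we get the following result.

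**4.3.1. Basic Corollary.** *There is a number $p_0$, depending only on $h$ and $\nu$, with the following property. Let $p>p_0$, let $Y$ be a smooth $W$-scheme, and let $V\in\mathcal M(Y[\frac1p])$. Suppose that for each $y\in Y(W)$ the fibre $V_y$ has a model in $\mathcal M(W)$. Then $V$ extends, uniquely, to a family in $\mathcal M(Y)$.*

**4.4. Néron models.** Let $O$ be a Dedekind ring with field of fractions $K$. A smooth, separated $O$-scheme $\mathcal X$ of finite type is a *Néron model* of $\mathcal X_K$ if the restriction map ${\rm Hom}_O(Y,\mathcal X)\to{\rm Hom}_K(Y_K,\mathcal X_K)$ is bijective for all smooth $O$-schemes $Y$.

**4.4.1. Proposition.** *Let $X_K$ be a smooth projective variety over $K$ such that $X_{\mathbb C}$ satisfies one of the conditions of Theorem 1.2. Then $X_K$ has a projective Néron model over $O_K[\frac1N]$ for some $N$.*

*Proof:* Choose $N$ divisible by the discriminant of $K$, and such that $X_K$ has a smooth projective model $\mathcal X$ over $O_K[\frac1N]$ for which the conclusion of Theorem 1.2 holds.

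Let $Y$ be smooth over $O_K[\frac1N]$, and let $f:Y_K\to X_K$ be a morphism. Let $\Gamma\subseteq Y\times\mathcal X$ be the schematic closure of the graph of $f$. Its formation commutes with flat base change. So Theorem 1.2 shows that $\Gamma\to Y$ becomes an isomorphism over the completed strict henselization of each closed point of ${\rm Spec}(O_K[\frac1N])$. By faithful flatness it is an isomorphism. Thus $f$ extends. The extension is unique because $\mathcal X$ is separated. $\square$

**4.5. Examples.** Proposition 4.4.1 applies to every smooth projective variety over $K$ that has a finite morphism to $\mathcal M_K$. Nothing is assumed about the Hodge structures of the manifolds it parametrizes, and these may be locally constant.

It also applies to every smooth projective variety over $K$ that is uniformized by a bounded symmetric domain, whether or not the lattice is arithmetic. Indeed, the adjoint representation gives a variation as in 1.2 (a). For compact Shimura varieties this recovers, at almost all primes, the Néron property found in [28] and [4].

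**4.6. Remarks. (a)** Some restriction on ramification is necessary. Siegel moduli schemes satisfy 1.2 (b), but their pointwise extension property fails over bases of ramification index at least $p$ (see [29] and [12]). Our proof uses unramifiedness for the lift $\iota$ and for the last step of Subsection 3.5. It gives no result for ramification indices strictly between $1$ and $p$.

**(b)** We do not make the number $N$ of Theorem 1.2 explicit. The $p$-adic argument needs only the inequality $p>n$. The other excluded primes come from the automorphism groups and from the spreading out in Subsection 4.1.
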